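\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{exa}[lem]{Example}
\newtheorem{rem}[lem]{Remark}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\bD}{\mathbb D}
\newcommand{\bL}{\mathbb L}
\newcommand{\bT}{\mathbb T}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\pf}{\noindent{\bf Proof}: }

\title{Reduced Gromov-Witten Invariants And Virasoro Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

The Virasoro conjecture of Eguchi, Hori and Xiong \cite{EHX} and of S. Katz is a system of differential equations for the descendant Gromov-Witten invariants of a smooth projective variety $V$. Liu and Tian \cite{LT} proved it in genus 0. In genus 1, Liu \cite{L} reduced it to one equation, $E^2F_1=\phi_2$, which expresses a derivative of the genus-1 potential by genus-0 data. He proved this equation for varieties with non-degenerate quantum cohomology, assuming one further genus-0 identity. The semisimple case was settled in \cite{DZ} in genus 1 and in \cite{Gi}, \cite{T} in all genera. Curves were treated in \cite{OP}, and complete intersections in \cite{GZZ} and \cite{Op}. A recent preprint of Liu and Wang \cite{LW} presents a proof for every $V$ in all genera.

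The conjecture says nothing about a curve class which can be deformed to a class that is not of Hodge type, because all its invariants vanish. For a K3 surface, one of the examples in \cite{L}, this applies to every non-zero effective class. Curves in such classes are counted by {\it reduced} invariants, and these violate the usual constraints. Oberdieck \cite[Section 0.3]{O} points out that no modified constraints were known for them, even conjecturally. Motivated by work of Maulik \cite{M}, he proposes a special case for K3 surfaces with undetermined coefficients \cite[Appendix B]{O}. In this paper we find Virasoro constraints for reduced invariants, and prove them in all genera and dimensions and with arbitrary insertions.

Let $V$ be connected of dimension $d$, and fix $A\in H_2(V,\mathbb Z)$. A class $\kappa\in H^1(V,T_V)$ acts on $H^*(V)=H^*(V,\mathbb C)$ by contraction. This is a derivation which sends $H^{p,q}$ to $H^{p-1,q+1}$, and any two such derivations commute. Fix $r\ge0$ and classes
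\begin{equation}\label{eqn:data}
\sigma_1,\dots,\sigma_r\in H^0(V,\Omega^2_V),\quad
\kappa_1,\dots,\kappa_r\in H^1(V,T_V),\quad
\int_A\kappa_\mu\sigma_\nu=\delta_{\mu\nu}.
\end{equation}
One can always take $r=0$. If $V$ has a holomorphic symplectic form and $A\ne0$ is effective, one can take $r=1$.

Let $\Mb_{g,n}$ be the moduli space of $n$-pointed stable maps $f:C\to V$ of class $A$, where $C$ may be disconnected and $g=1-\chi(\cO_C)$. The forms $\sigma_\nu$ define a surjection from its obstruction sheaf to $\cO^r$. Removing this quotient gives the reduced virtual class, whose dimension exceeds the usual one by $r$ (cf. \cite{KL}, \cite{KT}). For $x_i=z^{m_i}\gamma_i\in H^*(V)[z]$, let $\langle x_1,\dots,x_n\rangle_g$ be the integral of $\prod\psi_i^{m_i}\ev_i^*\gamma_i$ over this class. The {\it reduced partition function} is
\[ Z_A(t)=\sum_{g,n}\frac{\lambda^{2g-2}}{n!}\langle t,\dots,t\rangle_g,\qquad t=\sum_{m\ge0}t_mz^m,\quad t_m\in H^*(V). \]

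Choose a basis $\gamma_\alpha\in H^{p_\alpha,q_\alpha}(V)$, and write the class of the diagonal as $\sum\gamma^\alpha\otimes\gamma_\alpha$. Put
\[ b_\alpha=p_\alpha-\frac{d-1}2,\qquad s=\frac{3-d}2,\qquad c=c_1(V),\qquad v\sigma=\sum_\nu v_\nu\sigma_\nu, \]
where $v=(v_1,\dots,v_r)$ are variables. For $k\ge-1$, define an operator $\ell=\ell_k(v)$ on $H^*(V)[z,z^{-1}]$ by
\begin{equation}\label{eqn:ell}
\ell(z^m\gamma_\alpha)=z^{m-1}\sum_{j=0}^{k+1}\binom{k+1}j(v\sigma)^j\prod_{i=j}^k\bigl(c+(m+b_\alpha+i)z\bigr)\,\gamma_\alpha .
\end{equation}
Let $[\ ]_+$ denote the polynomial part in $z$, and $\partial_x$ the derivative in the direction $x$. The quantization of $\ell$ is
\begin{eqnarray*}
L_k(v)&=&\partial_{[\ell(t-z)]_+}+\frac{\lambda^2}2\sum_{j\ge0}\sum_\alpha\partial_{z^j\gamma^\alpha}\,\partial_{[\ell((-z)^{-j-1}\gamma_\alpha)]_+}\\
&&+\frac1{2\lambda^2}\int_V(c+v\sigma)^{k+1}t_0^2+\frac{\delta_{k,0}}{24}\int_V\bigl(s\,c_d(V)-c\,c_{d-1}(V)\bigr).
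\end{eqnarray*}
For odd classes, $\partial_x\partial_{x'}$ inserts $x,x'$ in this order. The operator $L_k(0)$ is the usual Virasoro operator. Write $L_k(v)=\sum_Iv^IL_{k,I}$, a finite sum over multi-indices, and put $K_\nu=\partial_{\kappa_\nu t}$.

\begin{thm}\label{thm:main}
For every smooth projective variety $V$, every class $A$ and all data (\ref{eqn:data}),
\[ \sum_IL_{k,I}\,K^I\,Z_A=0\qquad\mbox{for all }k\ge-1. \]
\end{thm}

For $r=0$ this is the Virasoro conjecture, that is, the theorem of \cite{LW}, and its genus-1 part is the equation $E^2F_1=\phi_2$. The new cases are those with $r>0$. Our proof covers all $r$ at once and does not assume the result of \cite{LW}.

In genus 1 we obtain a reduced counterpart of Liu's equation.

\begin{cor}\label{cor:g1}
If $\sigma$ is a holomorphic symplectic form and $\int_A\kappa\sigma=1$, then
\[ \langle\kappa^2(\sigma^2)\rangle_1=\frac12\sum_\alpha\Bigl(b_\alpha(1-b_\alpha)-\frac{5-d}{12}\Bigr)\langle\gamma^\alpha,\gamma_\alpha\rangle_0 . \]
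\end{cor}

The constraints also remove the descendants of the identity. For K3 surfaces this was done in \cite{O} for primitive classes, under a restriction on the insertions.

\begin{cor}\label{cor:unit}
If $d>0$ is even, the reduced invariants of class $A$ are determined by those whose insertions all lie in $H^{>0}(V)[z]$. This applies in particular to every curve class on a K3 surface, primitive or not.
\end{cor}

To prove the theorem, we twist the deformation complex of a stable map by a line bundle $\cO(y'-y)$, where $y$ is a marked point and $y'$ is infinitesimally close to it. We then compute one trace in coherent cohomology in two ways. The idea of comparing the universal curve with its nodes through such a trace appears in \cite{LW}. So do the cofactor map, of which Lemma~\ref{lem:fibre} is a relative version, and the map to the Atiyah algebra used in Section~\ref{sec:sections}. The localization in Section~\ref{sec:loc} follows the pattern of Bott's residue formula \cite{Bo}. The difficulty for $r>0$ is that the twist destroys the surjection to $\cO^r$. In Section~\ref{sec:cosection} we repair it by a quadratic term, and this term produces the operators $K_\nu$. For Virasoro constraints on moduli of sheaves on K3 surfaces, see \cite{W}.

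\section{Preliminaries}

In this section we explain how virtual integrals are computed by traces in coherent cohomology.

\subsection{Conventions}

All stacks, pullbacks, pushforwards and zero loci are derived. We write $\bT$ and $\bL$ for tangent and cotangent complexes, and $\fib$ for the fibre of a map of complexes. A {\it function} on a stack is a hypercohomology class of its structure sheaf, of any degree. Sections of line bundles are understood in the same way. A perfect complex $P$ of non-negative Tor amplitude on $S$ has a total space $|P|=\operatorname{Spec}\operatorname{Sym}P^\vee$, and we regard $\cO_{|P|}$ as a sheaf on $S$. Determinants are graded lines. We multiply odd classes by odd scalars, so that the insertions $x_i$ are even. The index $\nu$ is usually omitted.

We use Grothendieck duality in the following form (cf. \cite{GR}). A quasi-smooth map $M\to S$ has the dualizing complex $\bD_{M/S}=\det\bL_{M/S}[\operatorname{rk}\bL_{M/S}]$. A proper Deligne-Mumford map $\rho:M_1\to M_2$ of quasi-smooth $S$-stacks has a trace $\Tr:\rho_*\bD_{M_1/S}\to\bD_{M_2/S}$. Traces are compatible with composition and base change.

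\subsection{Integration along fibres}

For a perfect complex $P$, put $\bD(P)=\det P\,[-\operatorname{rk}P]$.

\begin{lem}\label{lem:fibre}
Let $\varphi:P\to P''$ be a map whose fibre $P'$ has amplitude $[1,2]$. There is an $\cO_{|P''|}$-linear map
\[ \varphi_!:\cO_{|P|}\longrightarrow\cO_{|P''|}\otimes\bD(P'), \]
compatible with composition and base change. If $P'=N[-1]$ for a vector bundle $N$, it is the Berezin integral, which takes the top exterior degree in $N^\vee$. If $P'=N[-2]$, then $\varphi_!1$ is the product of the components of $P''\to N[-1]$.
\end{lem}
\pf The stack $|P'[1]|$ is quasi-smooth over $S$ with dualizing complex $\bD(P')$. The map $|P|\to|P''|$ is the pullback of its zero section along $|P''|\to|P'[1]|$. Define $\varphi_!$ as the pullback of the trace of this zero section. For a composite of two maps, the corresponding zero section factors into base changes of the two zero sections. So the compatibilities follow from those of traces. The last two statements are the formulas for the trace of the origin in a symmetric algebra and in an exterior algebra. $\Box$

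\subsection{Virtual integrals}

Put $P_M=\bT_M[-1]$. The functions on $|P_M|$ of weight $p$ under scaling are the classes in $H^*(M,\Lambda^p\bL_M)$. Thus $H^*(V)$ is the ring of functions on $|P_V|$. The derivation $\kappa$ is the derivative of translation by $\kappa:\cO[-2]\to P_V$.

Let $\rho:M\to S$ be proper, quasi-smooth and Deligne-Mumford. Applying Lemma~\ref{lem:fibre} to $P_M\to\rho^*P_S$ and then taking the trace, we get a map $\rho_!$ from functions on $|P_M|$ to functions on $|P_S|$. For smooth varieties it is the Gysin map of Hodge cohomology. We integrate a class in $H^j(M,\Lambda^j\bL_M)$ with proper support over a $j$-cycle by pulling it back to resolutions of the components. On a smooth stack the integral over a divisor is given by multiplication by its first Chern class. Hence these integrals respect rational equivalence.

\begin{lem}\label{lem:vir}
Let $M$ be a proper quasi-smooth Deligne-Mumford stack with a closed immersion into a smooth Deligne-Mumford stack $U$. Let $\rho$ be its map to a point. Then $\rho_!G=\int_{[M]^{\rm vir}}G$ for every function $G$ on $|P_M|$.
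\end{lem}
\pf Let $\mathcal D\to\mathbb P^1$ be the deformation of $U$ to the normal bundle $p:N\to M$ \cite{KR}. It comes with a quasi-smooth closed immersion $j:M\times\mathbb P^1\to\mathcal D$. The class $j_!G$ has proper support. By base change, its integral over a general fibre $U$ is $\rho_!G$. In $\mathcal D$ the cycle $[U]$ is rationally equivalent to the classical normal cone in $N$, and therefore to $p^*[M]^{\rm vir}$. On $N$ the class $j_!G$ is the pushforward of $G$ by the zero section. So its integral over $p^*[M]^{\rm vir}$ is $\int_{[M]^{\rm vir}}G$. $\Box$

\medskip
The lemma applies to the derived moduli spaces of stable maps \cite{STV}. Indeed, the embedding in \cite[Appendix A]{GP} is constructed from direct images of relatively ample line bundles, and these exist on the derived stack.

\section{Reduced virtual classes}

In this section we express the reduced invariants, and the action of $\kappa$ on them, by one fibre integral. Let $M=\Mb_{g,n}$, with universal curve $\pi:C\to M$, markings $y_i$ and relative dualizing sheaf $\omega_\pi$. Put
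\[ \cE=f^*T_V,\qquad\cF=\fib\bigl(df:\bT_\pi(-y_1-\dots-y_n)\to\cE\bigr). \]
Then $P_M=\pi_*\cF$ \cite{STV}. The function $\ev_i^*\gamma$ is pulled back along $\cF\to\cE_{y_i}[-1]$. The function $\psi_i$ is the derivative at $y_i$ of the vector field component of $\cF$.

The form $\sigma$ gives a map $\cE\to\bL_\pi\to\omega_\pi$, $\xi\mapsto\sigma(df,\xi)$. Its composite with $df$ is the image of $f^*\sigma$ under $\Lambda^2\bL_\pi\to\bL_\pi\otimes\omega_\pi$. Over the stack of curves, this last map goes from a connective complex supported at the nodes to a torsion-free sheaf. It therefore has a unique null-homotopy, and we obtain
\begin{equation}\label{eqn:cos}
\cF\longrightarrow\omega_\pi^{\oplus r}[-1].
\end{equation}
Pushing forward and taking the trace gives $\Sigma:P_M\to\cO^r[-2]$. As a function, $\Sigma=\pi_!f^*\sigma$. On obstruction spaces it is the usual cosection.

\begin{lem}\label{lem:W}
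{\rm (i)} The map $\kappa:\cO^r[-2]\to\pi_*\cE[-1]\to P_M$ is a right inverse of $\Sigma$.

{\rm (ii)} There are canonical classes $W_\nu\in H^{-1}(M,\cO)$ with $dW_\nu=\Sigma_\nu$. On a boundary stratum they are unchanged if we normalize its nodes or discard a contracted rational component.
\end{lem}
\pf Let $\DR$ be the Hodge-completed derived de Rham complex, with its Hodge filtration $F$. It computes the singular cohomology of the classical truncation \cite{Bh}. Over the stack of curves, the trace on the top relative de Rham cohomology is horizontal. So it induces maps $\pi_*F^p\DR(C)\to F^{p-1}\DR(M)[-2]$, whose associated graded map is $\pi_!$. Like the trace, they commute with base change and with normalization of nodes.

Lift $\kappa_\mu\sigma_\nu$ to $H^2(F^1\DR(V))$. The fibre integral of its pullback is the constant $\delta_{\mu\nu}\in H^0(\DR(M))$. The image of this constant in $H^0(M,\cO)$ is $\Sigma_\nu\circ\kappa_\mu$. This proves (i).

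The fibre integral of $f^*\sigma_\nu$ lies in $H^0(F^1\DR(M))$ and lifts $\Sigma_\nu$. We have $H^{-1}(\DR(M))=0$, and $H^0(\DR(M))\to H^0(M,\cO)$ is injective. Hence $d:H^{-1}(M,\cO)\to H^0(F^1\DR(M))$ is bijective, and this defines $W_\nu$. On a contracted rational component $f^*\sigma_\nu$ comes from the base, so its fibre integral is zero. This proves (ii). $\Box$

\medskip
By (i), $\fib\Sigma$ has amplitude $[1,2]$, and $\bD(\fib\Sigma)=\bD_M[r]$. Let $u=(u_1,\dots,u_r)$ be the coordinates on $|\cO^r[-2]|$; they are even. Put $W=W_1\cdots W_r$. For a function $G$ on $|P_M|$ define
\[ \langle G\rangle^u_g=\Tr_M(W\cdot\Sigma_!G)\in\mathbb C[u]. \]

\begin{pro}\label{pro:u}
$\langle x_1,\dots,x_n\rangle^u_g=\langle e^{u\kappa}x_1,\dots,e^{u\kappa}x_n\rangle_g$.
\end{pro}
\pf Let $M^{\rm red}$ be the zero locus of $(W_\nu):M\to|\cO^r[-1]|$. It has the same truncation as $M$, and $P_{M^{\rm red}}$ is the restriction of $\fib\Sigma$. So it is quasi-smooth, and its virtual class is the reduced class. The trace of $M^{\rm red}\to M$ sends $1$ to $W$. The statement for $u=0$ now follows from Lemma~\ref{lem:vir}.

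In general, use $\kappa$ to write $P_M=\fib\Sigma\oplus\cO^r[-2]$. The second summand has no vector field component, and its evaluation at $y_i$ is $\kappa$. In these coordinates $\psi_i$ is independent of $u$, while $\ev_i^*\gamma$ becomes $\ev_i^*(e^{u\kappa}\gamma)$. Now apply the case $u=0$ to each coefficient. $\Box$

\section{A twisted deformation complex}

In this section we define a number $\Psi$ and show that it is an integral over the universal curve. Fix $k\ge-1$, $g$ and $x_1,\dots,x_n$. Put $M=\Mb_{g,n}$ and $M''=\Mb_{g-1,n+2}$. Call the last marking of $\Mb_{g,n+1}$ simply $y$. We say that a map is {\it exceptional} if the connected component through $y$ is contracted, and either has genus 0 and three markings or has genus 1 and one marking. The other maps form an open and closed substack $M'\subset\Mb_{g,n+1}$, whose truncation is the universal curve over that of $M$.

From now on $\pi:C\to M'$ is the universal curve over $M'$. We form $\cF$ using only $y_1,\dots,y_n$. Thus $P_{M'}=\fib(\pi_*\cF\to T_y)$, where $T$ is the relative tangent bundle of the smooth locus of $\pi$.

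\subsection{A residue}

Let $y'$ be a moving point in the smooth locus of $\pi$. Let $\Delta$ be the divisor $y'=y$, and put $\Theta=T_{y'}(-\Delta)$. This line bundle is canonically trivial on $\Delta$. Let $R\to M'$ be the space of triples
\[ (y',a,\tau),\qquad a\in T_{y'}\otimes\Theta,\quad\tau\in\Theta^{-2}, \]
such that $a\tau$ is the canonical section of $\cO(\Delta)$ and $\tau^{k+2}=0$.

Choose a local coordinate $w$ on the curve, and write $y,y'$ also for the coordinates of these points. Then $\theta=(y'-y)\partial_w$ is a frame of $\Theta$. In the induced frames,
\[ \cO_R=\cO_{M'}[a,\tau]/(\tau^{k+2}),\qquad y'-y=a\tau . \]
For a power series $G$ in $\tau$, put $\{G\}=(-1)^{k+1}(k+1)!\,[\tau^{k+1}]G$, where square brackets denote a coefficient. By the binomial theorem, (\ref{eqn:ell}) can be written as
\begin{equation}\label{eqn:gen}
z\,\ell_k(v)(z^m\gamma_\alpha)=\bigl\{e^{-\tau v\sigma}(1-\tau z)^{m+b_\alpha+k+c/z}\bigr\}\,z^m\gamma_\alpha .
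\end{equation}

\begin{lem}\label{lem:res}
The formula $\res(G\,\theta^{-2k-3})=[a^0]\{G\}$ defines a map $\Theta^{-2k-3}|_R[a^{-1}]\to\cO_{M'}$ which is independent of the coordinate.
\end{lem}
\pf Multiplying by $\tau^{-k-1}$ gives a polar part with values in $\Theta^{-1}=T_{y'}^\vee(\Delta)$. The frame $\theta^{-1}$ of this bundle is $dy'/(y'-y)$. Take the part of weight 0 in $a$ at fixed $y'$, and then the residue at $y'=y$. Both steps are intrinsic. Since $a^i\tau^j=a^{i-j}(y'-y)^j$, together they select the coefficient with $i=j=0$. $\Box$

\subsection{Two canonical sections}\label{sec:sections}

On the curve over $R$, let $\cL=\cO(y'-y)$. It is canonically trivial away from $y$. Near $y$ it has the frame $h=(w-y)/(w-y')$. We have $\cL_{y'}=\Theta$ and $h_{y'}=\theta$. Put
\[ P=\pi_*(\cF\otimes\cL). \]
Let $Q\subset|P|$ be the locus where the value of the vector field at $y'$ equals $a$. The insertions $x_i$ depend only on $\cF$ near $y_i$. So their product is a function on $Q$, which we call $\Gamma$.

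Let $\mathcal A$ be the relative Atiyah algebra of $\det\cE$ near $y$. It is the fibre product over $\cE$ of $T$ and the pullback of the Atiyah algebra of $\det T_V$. Hence $\cF\to T$ lifts canonically to $\cF\to\mathcal A$. After choosing a frame of $\det\cE$, a point of $Q$ gives the jet at $y'$ of an operator
\[ h\cdot\bigl(X(w)\partial_w+Y(w)\bigr),\qquad X(y')=a. \]
The same construction applies without a twist. The value of $Y$ at a marking is then the Atiyah class of $\det\cE$ there, and we fix the sign of $\cF\to\mathcal A$ so that it is $\ev^*c$. A vector field acts on $\omega_\pi$ by $X\partial_w+X'$, so this agrees with the convention $\psi=X'$.

\begin{lem}\label{lem:sections}
The expressions
\[ \varrho=\Bigl(\frac{X(y')}{X(y)}\Bigr)^{1/2}\theta,\qquad\Pi=\exp\Bigl(-\int_y^{y'}\frac YX\,dw\Bigr) \]
define sections on $Q$ of $\Theta$ and of $\det\cE_{y'}\otimes\det\cE_y^{-1}$ respectively.
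\end{lem}
\pf It suffices to define them on the space of jets $(X,Y)$ of order $k+1$ with $X(y')=a$, formed over the smooth stack of pointed curves with a line bundle. This space is classical, and $a$ is not a zero divisor on it. For a variable $x$, Taylor expansion gives $X(y'-xa\tau)=aU(x)$, where $U$ is regular and $U\equiv1$ modulo $\tau$. Therefore
\begin{equation}\label{eqn:sections}
\varrho=U(1)^{-1/2}\theta,\qquad\Pi=\exp\Bigl(-\tau\int_0^1\frac{Y(y'-xa\tau)}{U(x)}\,dx\Bigr)
\end{equation}
are regular. Independence of the choices can be checked where $a\ne0$. There $\Pi$ is the parallel transport of the connection determined by the operator. The values of the vector field at $y'$ and $y$ lie in $\Theta^2(\Delta)$ and $\cO(\Delta)$, and their ratio is $-\varrho^2$. The square root is fixed by $\varrho=1$ at $\tau=0$. $\Box$

\subsection{The twisted cosection}\label{sec:cosection}

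Tensor (\ref{eqn:cos}) with $\cL\to\cO(y')$ and take the residue at $y'$. This gives a map $(\cF\otimes\cL)_{y'}\to\cO^r[-1]$. Its fibre is the complex
\[ J=\bigl[\,T_{y'}\otimes\Theta\longrightarrow\cE_{y'}\otimes\Theta\longrightarrow\cO^r\,\bigr] \]
in degrees $0,1,2$. By the residue theorem, the trace of $\pi$ provides a null-homotopy of the residue on $\pi_*\omega_\pi(y')$. So restriction to $y'$ lifts to a map $\Phi:P\to J$. Since $\cL(-y')=\cO(-y)$, the fibre of $\Phi$ is
\begin{equation}\label{eqn:P0}
\fib\bigl(\pi_*\cF(-y)\to\cO^r[-2]\bigr)=\fib\bigl((d\,\ev_y,\Sigma):P_{M'}\to\cE_y[-1]\oplus\cO^r[-2]\bigr).
\end{equation}
This complex is pulled back from $M'$ and has amplitude $[1,2]$.

Let $Q_J\subset|J|$ be the locus where the first coordinate equals $a$. Its algebra of functions is $\cO_R[\xi,u]$, where $\xi$ denotes the $d$ odd coordinates on $\cE_{y'}\otimes\Theta$. Put $f'=df(\partial_w)_{y'}$. The differential of this algebra is
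\[ \delta\xi=\pm af',\qquad\delta u=\pm(y'-y)\,\sigma(f',\xi). \]
Thus $u$ is no longer closed. However, let $\sigma(\xi)$ be $\sigma$ regarded as a quadratic function. Then $\delta\sigma(\xi)=\pm a\,\sigma(f',\xi)$, and $y'-y=a\tau$. So there is a sign $\varepsilon$, depending only on the conventions, for which
\begin{equation}\label{eqn:closed}
u+\varepsilon\tau\sigma(\xi)
\end{equation}
is closed. This expression is independent of $w$ because $\tau\in\Theta^{-2}$. The identity holds in the Koszul algebra of a universal vector and a universal 2-form, so it holds over our derived base as well.

Setting (\ref{eqn:closed}) equal to zero defines a map of differential graded algebras $\cO_R[\xi,u]\to\cO_R[\xi]$. Let $\cI$ be the composite of $\Phi_!$, this substitution, and the Berezin integral in $\xi$. By (\ref{eqn:P0}), it is an $\cO_R$-linear map
\[ \cI:\cO_Q\longrightarrow\bD_{M'}[r]\otimes\det\cE_y\otimes\det\cE_{y'}^{-1}\otimes\Theta^{-d}. \]
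Multiplication by $\Pi\varrho^{d-3-2k}$ changes the target to $\bD_{M'}[r]\otimes\Theta^{-2k-3}$. We can therefore define
\begin{equation}\label{eqn:Psi}
\Psi=\Tr_{M'}\bigl(W\cdot\res\,\cI(\Gamma\,\Pi\,\varrho^{d-3-2k})\bigr).
\end{equation}

\begin{rem}\label{rem:Taylor}
{\rm Suppose that $a=0$ or $f'=0$ after a base change. Then $\delta=0$, and $u$ and $\sigma(\xi)$ are separately closed. By Taylor's formula and the linearity of $\Phi_!$, the substitution can then be replaced by the following rule: multiply the integrand by $e^{-\varepsilon\tau v\sigma(\xi)}$, and read $v^I$ as $\partial_u^I|_{u=0}$ after integration. We use this meaning of $v$ from now on, and we put $\ell=\ell_k(\varepsilon v)$.}
\end{rem}

\begin{pro}\label{pro:main}
$\Psi$ is the contribution of $M'$ to $\langle\ell(z),x_1,\dots,x_n\rangle^u_g$.
\end{pro}
\pf On sections without poles, $\res$ depends only on the restriction to $a=0$. There $y'=y$ and $\cL=\cO$. So $Q$ is the pullback of $|P_{M'}|$, $u=\Sigma$, and $\sigma(\xi)=\ev_y^*\sigma$. In (\ref{eqn:sections}) we have $U(x)=1-x\tau\psi$ and $Y=c$, with both classes taken at $y$. Hence
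\[ \Pi\varrho^{d-3-2k}=(1-\tau\psi)^{s+k+c/\psi}. \]
By Lemma~\ref{lem:fibre}, $\Phi_!$ followed by the Berezin integral is $\Sigma_!$. The statement follows from Remark~\ref{rem:Taylor} and from (\ref{eqn:gen}) with $m=1$ and $\gamma_\alpha=1$, for which $m+b_\alpha=s$. $\Box$

\section{Localization}\label{sec:loc}

Since $\cI$ is $\cO_R$-linear, Lemma~\ref{lem:res} shows that $\Psi$ can also be computed after inverting $a$. We do this in the present section.

A closed point of $Q$ with $a\ne0$ is a stable map together with a vector field which preserves $(C,y_1,\dots,y_n,f)$ and does not vanish at $y$. The map is not exceptional. So $y$ lies on a contracted $\mathbb P^1$ with exactly two other special points, and the vector field is a rotation of this $\mathbb P^1$. We choose its coordinate $w$ so that these two points are $0,\infty$ and $y=1$. Such maps form the following boundary strata $\iota:B\to M'$.
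\begin{itemize}
\item For $1\le i\le n$, the stratum $B_i\cong M$, where $y_i=0$ and $\infty$ is a node.
\item The stratum $B_0=M''\times_{V\times V}V$, where the last two markings $y_+,y_-$ of $M''$ are glued to $0,\infty$.
\end{itemize}
Their images are the marked sections and the nodal locus of the universal curve over $M$. In particular they are disjoint. The stratum $B_0$ covers its image twice.

On each stratum, $h$ is a global frame of $\cL|_{\mathbb P^1}$. In the canonical trivialization its values are $h(\infty)=1$ and $h(0)=\eta$, where $\eta=1/y'$. Put $z=a\eta$. Since $y'=1+a\tau$, we have
\begin{equation}\label{eqn:eta}
\eta=1-\tau z,\qquad\frac{da}a=\frac{dz}{\eta z}\quad\mbox{at fixed }\tau .
\end{equation}

Normalize the curve at the nodes lying on $\mathbb P^1$. Define $\cF_B$ in the same way as $\cF$, using vector fields on this normalization which vanish at the branches. There is a triangle $\cF_B\to\cF\to N[-1]$. Here $N$ is the normal bundle of $\iota$, which is the sum of the smoothing lines, placed at the nodes. Define $Q_B$ and $\cI_B$ from $\cF_B$ as before. A point of $Q_B$ gives the vector field $zhw\partial_w$ on $\mathbb P^1$. Its derivatives at $0$ and $\infty$ are $\eta z$ and $-z$.

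The map $\pi_*(\cF_B\otimes\cL)\to\iota^*P$ has fibre $N[-2]$, and $\bD(N[-2])=\bD_{B/M'}$. So Lemma~\ref{lem:fibre} and the trace of $\iota$ give an $\cO_Q$-linear map $\iota_!:\iota_*\cO_{Q_B}\to\cO_Q$. Compatibility with composition gives
\begin{equation}\label{eqn:push}
\cI\circ\iota_!=\Tr\circ\,\cI_B .
\end{equation}

\begin{lem}\label{lem:Euler}
The function $\mathsf e=\frac12\iota_{0!}1+\sum_{i=1}^n\iota_{i!}1$ restricts to $z-\psi_i$ on $Q_{B_i}$ for $i\ge1$, and to $(-\eta z-\psi_+)(z-\psi_-)$ on $Q_{B_0}$. It is invertible where $a\ne0$.
\end{lem}
\pf The maps $\iota$ are pulled back from boundary strata of a smooth stack, namely that of stable curves with a degree attached to each component. On this stack $\mathcal N=\pi_*\mathcal H^1(\bT_\pi)$ is locally $\bigoplus_j\cO/(q_j)$, where the $q_j$ are smoothing parameters. Hence $|\mathcal N[-1]|$ is classical, with local equations $q_je_j=0$ for fibre coordinates $e_j$.

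Since $\cL$ is trivialized at the nodes, there is a map $P\to\mathcal N[-1]$. The map $\iota^*P\to N[-1]$ factors through it. So $\iota_!1$ is pulled back from a function on this classical stack, and that function can be computed locally. By Lemma~\ref{lem:fibre} and the Koszul resolution of the $q_j$, each local branch of the stratum contributes the product of the $e_j$ of its nodes. On the stratum, $e_j$ is the weight of the vector field on the smoothing line. This is minus the sum of its derivatives on the two branches; the sign is that of the self-intersection formula, which is the case $\cL=\cO$. The two formulas follow.

At a closed point with $a\ne0$ we have $\eta=1$ and $z=a$, and the $\psi$-classes in these formulas vanish. So $\mathsf e$ is non-zero there. $\Box$

\begin{pro}\label{pro:loc}
\begin{eqnarray*}
\Psi&=&\sum_{i=1}^n\langle x_1,\dots,[\ell x_i]_+,\dots,x_n\rangle^u_g\\
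&&+\frac12\sum_{j\ge0}\sum_\alpha\bigl\langle z^j\gamma^\alpha,[\ell((-z)^{-j-1}\gamma_\alpha)]_+,x_1,\dots,x_n\bigr\rangle^u_{g-1}.
\end{eqnarray*}
\end{pro}
\pf Invert $a$, and write the integrand $G$ of (\ref{eqn:Psi}) as $\mathsf e\cdot(G/\mathsf e)$. By the linearity of $\iota_!$ and (\ref{eqn:push}), $\Psi$ is a sum over the strata of the same expression formed with $\cI_B$ and $G/\mathsf e$. The stratum $B_0$ has weight $\frac12$. The $\psi$-classes of $M$ and $M''$ are nilpotent, so we may expand $1/\mathsf e$ in them. By Lemma~\ref{lem:W}, $W$ restricts to the class $W$ of $M$ or $M''$.

The map $f$ is constant on $\mathbb P^1$. Hence $f'=0$, and $u$ is the function $\Sigma$ of $M$ or $M''$. Also $R\Gamma(\mathbb P^1,\cL)=\cO\cdot h$. So the $\cE$-component of a point of $Q_B$ on $\mathbb P^1$ is $h\xi$, with value $\xi$ at $\infty$ and $\eta\xi$ at $0$. We have $X=zw$ and $Y=c$. Here $c$, like $\sigma(\xi)$, is evaluated at the marking glued to $\infty$. It follows that
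\[ \varrho=\eta^{-1/2}\theta,\qquad\Pi=\eta^{c/z}. \]
By (\ref{eqn:eta}) and Remark~\ref{rem:Taylor}, we must integrate
\begin{equation}\label{eqn:integrand}
[z^0]\bigl\{e^{-\varepsilon\tau v\sigma}\,\eta^{s-1+k+c/z}\;\Gamma/\mathsf e\bigr\},
\end{equation}
where the coefficients are taken after integration. The complex $\cF_B(-y)$ has no cohomology on $\mathbb P^1$. So the fibre of $\Phi$ for $B$ is the fibre of $(d\,\ev,\Sigma)$ on $M$ or $M''$, where $\ev$ is evaluation at the glued markings. This identification does not depend on $a$ or $\tau$. Therefore the determinant lines contribute no further factor.

Consider $B_i$ with $i\ge1$. Here $Q_B$ is the pullback of $|P_M|$, and the integral is $\langle\ \rangle^u_g$. An insertion $x_i=z^m\gamma_\alpha$ restricts to $\eta^{m+p_\alpha}z^m\gamma_\alpha$. Since $s-1+p_\alpha=b_\alpha$, formula (\ref{eqn:gen}) shows that (\ref{eqn:integrand}) replaces $x_i$ by
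\[ [z^0]\,\frac{z\,\ell x_i}{z-\psi_i}=[\ell x_i]_+\big|_{z=\psi_i}. \]
This gives the first sum.

Now consider $B_0$. Here $Q_B$ is the pullback of $|P_{M''}|\to|P_V|\times|P_V|$ along
\begin{equation}\label{eqn:graph}
|P_V|\longrightarrow|P_V|\times|P_V|,\qquad\xi\longmapsto(\eta\xi,\xi).
\end{equation}
Let $G$ be a function on $|P_{M''}|$. Integrate it along the fibre of $(d\,\ev,\Sigma)$, multiply by $W$, and take the trace along $\ev:M''\to V\times V$. The result is a class $\overline G\in H^*(V\times V)[u]$ which satisfies $\int\overline G\,\chi=\langle G\,\ev^*\chi\rangle^u_{g-1}$ for all $\chi$. By base change, the integral of $G$ for $B_0$ is the integral over $V$ of the pullback of $\overline G$ by (\ref{eqn:graph}). This pullback multiplies a component of holomorphic degree $p$ in the first factor by $\eta^p$, and then restricts it to the diagonal. The component which pairs with $\gamma^\alpha$ has degree $p_\alpha$. Hence the integral is
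\[ \sum_\alpha\eta^{p_\alpha}\langle G\,\ev_+^*\gamma^\alpha\,\ev_-^*\gamma_\alpha\rangle^u_{g-1}. \]
Now use $(-\eta z-\psi_+)^{-1}=\sum_j\psi_+^j\,\eta^{-j-1}(-z)^{-j-1}$ and formula (\ref{eqn:gen}) with $m=-j-1$. The insertion at $y_-$ which accompanies $\psi_+^j\,\ev_+^*\gamma^\alpha$ is
\[ [z^0]\,\frac{z\,\ell((-z)^{-j-1}\gamma_\alpha)}{z-\psi_-}=[\ell((-z)^{-j-1}\gamma_\alpha)]_+\big|_{z=\psi_-}. \]
This gives the second sum. $\Box$

\medskip\noindent
{\bf Proof of Theorem~\ref{thm:main}}: We first add the exceptional components to Proposition~\ref{pro:main}. Each of them is a product, and $\Sigma$ and $W$ are pulled back from the factor not containing $y$. The components of genus 0 contribute
\[ \sum_{i<j}\int_V(c+\varepsilon v\sigma)^{k+1}x_i(0)x_j(0)\cdot\langle x_1,\dots,\widehat{x_i},\dots,\widehat{x_j},\dots,x_n\rangle^u_{g+1}. \]
For the component of genus 1, note that the coefficient of $v^I$ in $\ell(z)$ has Hodge type $(k+1+|I|,\,k+1-|I|)$. The virtual class $c_d(V)-\lambda_1c_{d-1}(V)$ has dimension 1. So this component contributes
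\[ \frac{\delta_{k,0}}{24}\int_V\bigl(s\,c_d(V)-c\,c_{d-1}(V)\bigr)\cdot\langle x_1,\dots,x_n\rangle^u_g . \]
These are the last two terms of $L_k(\varepsilon v)$. Propositions~\ref{pro:u}, \ref{pro:main} and \ref{pro:loc} now give
\begin{equation}\label{eqn:final}
L_k(\varepsilon\partial_u)\,Z_A(e^{u\kappa}t)\big|_{u=0}=0 .
\end{equation}

The sign $\varepsilon$ is the same for all $V$, so one example determines it. Let $A$ be the class of a smooth rational curve on a K3 surface, and take $r=1$ and $k=g=n=0$. Then $\langle\ \rangle_0=1$, the truncation of $M'$ is $\mathbb P^1$, and $\ell(z)=\frac12z+\varepsilon v\sigma$. Proposition~\ref{pro:main} gives $\Psi=-1+\varepsilon$, and Proposition~\ref{pro:loc} gives $\Psi=0$. Hence $\varepsilon=1$. Since $\partial_u^IZ_A(e^{u\kappa}t)|_{u=0}=K^IZ_A$, equation (\ref{eqn:final}) is the theorem. $\Box$

\begin{rem}
{\rm Apart from the $u$-dependence in Proposition~\ref{pro:u}, the classes $\kappa_\nu$ were used only to show that the cosection is surjective. If it is surjective on all $\Mb_{g,n}$ for some other reason, the same equations hold for the polynomials $\langle\cdots\rangle^u_g$. Their constant terms are the reduced invariants. In that generality we do not know how to express their other coefficients by these invariants.}
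\end{rem}

\section{Applications}

In this section we derive the two corollaries and compare the constraints with known computations.

\medskip\noindent
{\bf Proof of Corollary~\ref{cor:g1}}: Put $H=\kappa\sigma$. The constraint with $k=g=1$ and no insertions reads
\begin{equation}\label{eqn:g1}
s(s+1)\langle z^2\rangle_1+2(s+1)\langle zH\rangle_1+\langle\kappa^2(\sigma^2)\rangle_1=\frac12\sum_\alpha b_\alpha(1-b_\alpha)\langle\gamma^\alpha,\gamma_\alpha\rangle_0 .
\end{equation}
Each non-constant connected component of a map has its own surjective cosection. So the reduced class vanishes when there are two such components. Since the odd Chern classes of $V$ vanish, contracted components do not contribute to (\ref{eqn:g1}) either. Thus these are connected invariants.

Apply the genus-1 topological recursion relation \cite[Section 1.3]{L} to connected reduced invariants. Its product term vanishes, because every ordinary invariant with one primary insertion is zero in genus 1, and every ordinary two-point invariant is zero in genus 0. Hence
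\[ \langle z^{m+1}\gamma\rangle_1=\frac1{24}\sum_\alpha\langle z^m\gamma,\gamma^\alpha,\gamma_\alpha\rangle_0^{\rm conn}. \]
The dilaton equation gives $\langle z^2\rangle_1=0$. The divisor equation gives $\langle zH\rangle_1=\frac1{24}\sum\langle\gamma^\alpha,\gamma_\alpha\rangle_0$. Substitute these values and $2(s+1)=5-d$ in (\ref{eqn:g1}). $\Box$

\medskip\noindent
{\bf Proof of Corollary~\ref{cor:unit}}: Define the height of an invariant as the sum of $m+1$ over its insertions $z^m\cdot1$. In the constraint for $k$ and $x_1,\dots,x_n$, the invariant $\langle z^{k+1},x_1,\dots,x_n\rangle_g$ has coefficient $-s(s+1)\cdots(s+k)$. This is non-zero because $s$ is not an integer. Every other term has smaller height. Indeed, $\kappa$ and multiplication by $c$ or $\sigma$ never produce the identity class. The remaining linear and quadratic terms of $L_k(v)$ add at most $\max(k,0)$ to the height, whereas $z^{k+1}$ adds $k+2$. The corollary follows by induction on the height. $\Box$

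\begin{exa}
{\rm Let $V$ be a K3 surface and $r=1$. Since $\sigma^2=0$, the constraints are
\[ (L_{k,0}+L_{k,1}K)\,Z_A=0 . \]
Here $H=\kappa\sigma$ may be any class of type $(1,1)$ with $H\cdot A=1$. Let $\mathsf p$ be the class of a point. Take $k=g=2$ and no insertions, and simplify by the string, dilaton and divisor equations. We obtain, for every $A\ne0$,
\[ 5\langle z^3\rangle_2=\langle zA\rangle_1+9\langle\mathsf p\rangle_1-30\langle z^2H\rangle_2 . \]
For the class of a smooth rational curve, the formula of \cite{M} gives the values $\frac1{120}$, $\frac16$, $0$, $\frac1{240}$ for these four invariants. They satisfy the equation. For primitive classes, the formulas in \cite[Sections 0.2 and 0.3]{O} give the generating series $f_1+2f_2$, $4f_1+96G_2^2$, $f_1$ and $f_2$, each divided by the modular discriminant. Here $f_1=-2G_2^2+\frac56G_4$ and $f_2=2G_2^2+\frac16G_4$, where $G_2$ and $G_4$ are Eisenstein series. These series satisfy the equation as well.}
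\end{exa}

\begin{exa}
{\rm Let $V$ be a holomorphic symplectic fourfold containing a Lagrangian plane. Let $A$ be $m$ times the class of a line, and suppose that all curves of class $A$ lie in the plane. Let $D$ be a $(1,1)$-class of degree 1 on the line. The plane has self-intersection 3, and $\kappa^2(\sigma^2)$ restricts to $2D^2/m^2$ on it. So Corollary~\ref{cor:g1} becomes
\[ \langle D^2\rangle_1=\frac{m^2}8\,\langle D^2,D^2\rangle_0 . \]
This agrees with the values $(-1)^{m-1}m/8$ and $(-1)^{m-1}/m$ computed in \cite{COT}. It tests the term of the constraints which is quadratic in $K$.}
\end{exa}

\end{document}
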